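\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ts}{\vspace{\baselineskip}\noindent{\bf Proof.}$\;\;$}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\FF}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Frac}{{\rm Frac}}

\begin{document}

\title[Birational equivalence over finite fields]
{Birational equivalence over finite fields is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a variety $X$ over $\FF_p$ such that no
algorithm decides whether a given variety over $\FF_p$ is birational to $X$.
Thus the isomorphism problem for finitely generated fields of characteristic
$p$ is unsolvable. The same holds over $\overline{\FF}_p$, and for stable
birational equivalence. The proof uses explicit correspondences between
bundles of Pfister quadrics.
\end{abstract}

\maketitle

\section{The problem}

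\subsection{}
A variety over $\FF_p$, and hence a finitely generated field of characteristic
$p$, is described by a finite list of polynomials. If two such varieties are
birational, one finds this out by running through all pairs of rational maps
between them. If they are not, this search does not end. One would like to know
whether some other procedure settles both cases; see \cite{Po2} for this circle
of questions.

In group theory many problems of this kind are known to be unsolvable. A
product of two free groups of rank two embeds in $\GL_4(\ZZ)$, so \cite{Mi}
gives the following.

\vspace{\baselineskip}\noindent
{\bf Proposition (Mihailova).}
{\sl There is a finitely generated subgroup
$\Gamma=\langle\gamma_1,\ldots,\gamma_s\rangle$ of $\GL_4(\ZZ)$ such that no
algorithm decides whether a given matrix lies in $\Gamma$.}

\vspace{\baselineskip}

We fix such a group and turn membership in it into birational equivalence.
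Two varieties are called stably birational if they become birational after
multiplying each by a projective space.

\subsection{Theorem}\label{main}
{\sl Let $p$ be a prime. There is an algorithm which attaches to each
$\sigma\in\GL_4(\ZZ)$ a geometrically integral variety $X_\sigma$ over $\FF_p$,
of dimension independent of $\sigma$, with the following properties.
\begin{enumerate}
\item If $\sigma\in\Gamma$, then $X_\sigma$ and $X_1$ are birational over
$\FF_p$.
\item If $\sigma\notin\Gamma$, then $X_\sigma$ and $X_1$ are not stably
birational over any field containing $\FF_p$.
\end{enumerate}
Consequently, birational and stable birational equivalence are undecidable over
every finite field and over $\overline{\FF}_p$. No algorithm decides whether a
finitely generated field of characteristic $p$ is isomorphic to the fixed field
$\FF_p(X_1)$.}

\vspace{\baselineskip}\noindent
In characteristic $p$ one may also classify function fields up to purely
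inseparable extensions. For odd $p$ this is undecidable as well.

\subsection{Proposition}\label{perf}
{\sl If $p$ is odd, the perfect closures of $\FF_p(X_\sigma)$ and $\FF_p(X_1)$
are isomorphic if and only if $\sigma\in\Gamma$.}

\subsection{General results.}\label{general}
A quadratic form is called nondegenerate if its polar form is. A Pfister form
is a form $\bigoplus_I\lambda^Iq$, where $q$ is the norm form of a quadratic
\'etale algebra, $I$ runs over the subsets of $\{1,\ldots,N\}$, and
$\lambda^I=\prod_{i\in I}\lambda_i$ for nonzero scalars $\lambda_i$. For a
Pfister form $\varphi$ over a field $F$, let $D(F)$ be the set of its nonzero
values. The following facts hold in every characteristic.

\begin{itemize}
\item[(a)] $D(F)$ is the group of those $c\in F^\times$ for which
$c\varphi\cong\varphi$. It equals $F^\times$ if $\varphi$ is isotropic
(Pfister, see \cite[\S9]{EKM}).
\item[(b)] If $F'/F$ is a finite extension, the norm maps $D(F')$ into $D(F)$
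(Scharlau's norm principle, see \cite[\S20]{EKM}).
\item[(c)] Two quadratic forms of even rank over a henselian local ring which
have the same nondegenerate reduction are isometric. Indeed, the scheme of
isometries between them is smooth.
\item[(d)] If a quadratic form $\psi$ over the ring of a valuation $w$ has
anisotropic reduction, then $w(\psi(u))=2\min_i w(u_i)$. To see this, divide
$u$ by a coordinate of least valuation.
\end{itemize}
Valuations are allowed to have any rank.

\subsection{Summary.}
In section \ref{var} we construct a subvariety $Z$ of $(\PP^1)^m$ in which two
given points are joined by a chain of coordinate lines if $\sigma\in\Gamma$,
and by no chain of rational curves otherwise. To a point $b$ of $Z$ we attach a
geometrically rational variety $V_b$ over a finitely generated field $K$.

When $b$ is moved to $b'$ along a coordinate line in $Z$, we write down a
correspondence between $V_b$ and $V_{b'}$ (section \ref{corr}). It is stably
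rational over both, provided certain functions are values of a Pfister form.
In section \ref{lift} we find one form and one field $K$ which serve for all
the moves that are needed. Thus the dimension stays bounded, however long the
chain may be.

Conversely, a $K$-point of $V_b$ degenerates to a chain of rational curves in
$Z$ from $b$ to a base point. Since $K$ can be recognized inside the function
field of $V_b$, this proves the theorem (section \ref{points}).

\subsection{Previous work.}
Pheidas \cite{Ph} and Videla \cite{Vi} showed that Hilbert's tenth problem over
$\FF_p(t)$ is unsolvable. So one cannot decide whether a morphism to $\PP^1$
has a rational section. Boege and Yashfe \cite{BY} recently used this to prove
that algebraic matroids cannot be recognized. In characteristic zero, Poonen
\cite{Po1} proved that one cannot decide whether some automorphism maps a given
point into a given subvariety. On the other hand, the existence of a birational
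map of bounded degree is decidable \cite{Tr}. These results do not settle the
problem considered here.

Several of our tools have older relatives. Varieties defined by Pfister forms
were studied by Colliot-Th\'el\`ene \cite{CT}. The equation of our
correspondence is modelled on the descent varieties of Ch\^atelet surfaces,
which are used in \cite{BCSS} to prove stable rationality. The ring in
Lemma~\ref{units} is a holomorphy ring of the kind considered by Dress and by
Roquette \cite{Ro}. The idea of adjoining variables in order to place given
data inside an anisotropic Pfister form occurs in the work of Hoffmann
\cite{Ho} and Vishik \cite{Vs}.

\section{The varieties $V_b$}\label{var}

\subsection{The constants.}\label{const}
Let $k=\FF_p$. Fix an elliptic curve $E$ over $k$ and a local parameter
$\pi\in k(E)$ at the origin. All our parameters will be functions on copies of
$E$; the reason appears in \ref{concl}.

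Put $\kappa=k(E^3)$. The first projection is a point $P\in E(\kappa)$ of
infinite order. Let $a$ be the function $1/\pi$ on the second factor and $\nu$
the function $\pi$ on the third. Put $\kappa_N=\kappa(E^N)$, and let
$\lambda_i$ be the function $\pi$ on the $i$-th new factor. Define
$$
q(X,Y)=X^2+XY+aY^2,\qquad
\varphi_N=\bigoplus_{I\subset\{1,\ldots,N\}}\lambda^Iq .
$$
We write $q(y)$ for $q(y,1)$, and $D_N(F)$ for the group of nonzero values of
$\varphi_N$ over $F$.

Since $a$ has a simple pole, $q$ is anisotropic. It is the norm form of a
separable quadratic extension $\Lambda$ of $\kappa$. Each of the functions
$\lambda_i$ and $\nu$ has a simple zero on its own factor. Applying
\ref{general}(d) to these zeros one at a time, we see that
\begin{equation}\label{aniso}
\varphi_N\perp-\nu\varphi_N\quad\mbox{is anisotropic over }k'(E^{N+3})
\end{equation}
for every field $k'$ containing $k$.

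Let $O_N\subset\kappa_N[[t]]$ be the henselization of $\kappa_N[t]_{(t)}$.
Expansion in $t=\pi$ embeds $\kappa_N(E)$ in $\Frac(O_N)$. A {\em field of
constants of level $N$} is a finite extension $M$ of $\kappa_N(E)$ inside
$\Frac(O_N)$. Finitely many such fields, of any levels, are contained in a
single one, whose level may be taken as large as we please.

\subsection{Admissible valuations.}\label{adm}
A valuation $w$ of a field $F\supset\kappa(t)$ is called {\em admissible} if it
is trivial on $\kappa$, if $w(t)>0$, and if $q$ is anisotropic over its residue
field. Then $w(q(X,Y))=2\min(w(X),w(Y))$. In particular $1/q(y)$ and $y/q(y)$
are $w$-integral for all $y\in F$. Moreover
$$
\frac1{q(y)}-\frac1{q(y')}=(y'-y)\frac{y+y'+1}{q(y)q(y')},\qquad
\frac y{q(y)}-\frac{y'}{q(y')}=(y-y')\frac{a-yy'}{q(y)q(y')}.
$$
So if $g$ is a polynomial in the functions $1/q(x_i)$ and $x_i/q(x_i)$ with
$w$-integral coefficients, and $\xi,\xi'$ are points with coordinates in $F$,
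then
\begin{equation}\label{lip}
w(g(\xi))\geq0,\qquad w(g(\xi)-g(\xi'))\geq\min_iw(\xi_i-\xi'_i).
\end{equation}

For $d=2,4,8,\ldots$ define a form $\Theta_d$ of degree $d$ in $d$ variables by
$\Theta_2=q$ and $\Theta_{2d}(X,Y)=q(\Theta_d(X),\Theta_d(Y))$. Its values are
values of $q$, and $\Theta_d(X_1,0,\ldots,0)=X_1^d$. It has no nontrivial zero
over $\kappa$, and for admissible $w$ one has
\begin{equation}\label{theta}
w(\Theta_d(X))=d\min_iw(X_i).
\end{equation}
Shorter vectors $X$ are filled up with zeros.

\subsection{The variety $Z$.}\label{Z}
Consider the abelian variety $A=M_4(\ZZ)\otimes E\cong E^{16}$ over $\kappa$,
on which $\GL_4(\ZZ)$ acts by left multiplication. Put
$\alpha_\sigma=\sigma\otimes P\in A(\kappa)$. As $P$ has infinite order,
$\alpha_\sigma\in\Gamma\alpha_1$ if and only if $\sigma\in\Gamma$.

Choose distinct closed points $Q_1,Q_2$ of $E_\kappa$ whose residue fields
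contain $\Lambda$. Generators of the coordinate rings of $E_\kappa-Q_1$ and of
$E_\kappa-Q_2$ together define a closed immersion of $E_\kappa$ in a product of
projective lines. This gives a closed immersion
$$
A\;\subset\;\Pi=(\PP^1)^l.
$$
A point of $E$ over a field which does not contain $\Lambda$ avoids $Q_1$ and
$Q_2$. Hence the points of $A$ over such a field have finite coordinates.
Applying this to a residue field we find:
\begin{equation}\label{bdd}
\mbox{\sl if $w$ is admissible on $F$, all points of $A(F)$ have $w$-integral
coordinates.}
\end{equation}

Let $C\subset A\times A$ be the union of the diagonal and the graphs of
$\gamma_1,\ldots,\gamma_s$. With $m=2l+1$, put
$$
Z=(A\times\Pi\times\{0\})\;\cup\;(C\times\PP^1)\;\cup\;
(\Pi\times A\times\{1\})\;\subset\;(\PP^1)^m,
$$
and for a point $\alpha$ of $A$ put $b(\alpha)=(\alpha,0,0)\in Z$.

\subsection{Lemma.}\label{chain}
{\sl If, over some extension of $\kappa$, the points $b(\alpha_\sigma)$ and
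$b(\alpha_1)$ are joined by a chain of rational curves in $Z$, then
$\sigma\in\Gamma$.}

\ts
To a geometric point in one of the first two pieces of $Z$, attach the
$\Gamma$-orbit of its first component. To a point in one of the last two
pieces, attach the orbit of its second component. By the definition of $C$
these rules are compatible. A rational curve in $Z$ lies in one of the pieces,
and every map from $\PP^1$ to $A$ is constant. So the orbit does not change
along the chain.
\qed

\subsection{The equations.}\label{eqs}
We add a coordinate $x_0$ to the coordinates $x_1,\ldots,x_m$ and put
$$
\widehat Z=(\{0\}\times Z)\;\cup\;(\PP^1\times\{b(\alpha_1)\})\;\subset\;
(\PP^1)^{m+1}.
$$
Let $U\subset(\PP^1)^{m+1}$ be the complement of the divisors $q(x_i)=0$. It is
affine, and its coordinate ring is generated over $\kappa$ by the $1/q(x_i)$
and the $x_i/q(x_i)$. Choose a power $d>m$ of $2$ and generators
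$g=(g_1,\ldots,g_d)$ of the ideal of $\widehat Z\cap U$. Write
$\Theta=\Theta_d$. For $b=(b_1,\ldots,b_m)$ we put $b_0=0$ and
$$
f=t^d+\nu\,\Theta(g(x)),\qquad
h_b=t^{3d}+\nu\,\Theta(x_0-b_0,\ldots,x_m-b_m).
$$
One may think of $f=0$ as the boundary of a $t$-adic tube around $\widehat Z$,
and of $h_b=0$ as the boundary of a much smaller ball around $(0,b)$.

Let $M$ be a field of constants of level $N$, to be chosen in \ref{concl}. Put
$K=M(E)$, and let $z$ be the function $\pi$ on this last copy of $E$. Then $K$
is a finite extension of $k(E^{N+5})$, and
$$
K\;\subset\;\Frac\,\kappa_N[[t,z]].
$$
In particular $K$ is a regular extension of $k$. We identify $x_0$ with
$z/t\in K$, which is transcendental over $M$, and put
$c=t^{3d}+\nu x_0^d\in K^\times$. For $b\in\kappa^m$ define
$$
V_b:\qquad \varphi_N(u)=f,\qquad\varphi_N(u')=c\,h_b .
$$
This is a variety over $K$ with coordinates $x_1,\ldots,x_m,u,u'$, where
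$q(x_i)\neq0$. It is geometrically integral and geometrically rational, because
$\varphi_N$ becomes hyperbolic over $\overline K$. We denote its function field
by $L_b$.

For $b=b(\alpha_1)$ the variety $V_b$ has a smooth $K$-point. It is given by
$x_i=b_i$ for $1\leq i\leq m$, $u=(t^{d/2},0,\ldots,0)$ and
$u'=(c,0,\ldots,0)$.

\section{The correspondence}\label{corr}

\subsection{Lemma.}\label{rat}
{\sl Let $\varphi$ be a Pfister form of dimension $n$ over a field $F$. Let $B$
be a product of finite field extensions of $F$, of total degree $e\geq1$, with
$n\geq2e+2$. Let $\ell\in B[T]$ have degree at most one, and assume that for
some $r\in F$ the element $\ell(r)$ is a unit and a value of $\varphi$ on
$B^n$. Then
$$
W:\qquad \varphi(u)=\ell(T),\qquad \ell(T)\mbox{ a unit},
$$
with $T$ a scalar and $u\in B^n$, is a geometrically integral $F$-variety. Its
product with affine $n$-space is rational over $F$, of dimension at most
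$(e+1)n$.}

\ts
Over an algebraically closed field, $B$ becomes a product of local Artin rings.
For a unit $\epsilon$ the quadric $\varphi(u)=\epsilon$ is smooth. So the
scheme of its solutions in $B^n$ is a tower of affine space bundles over a
product of irreducible quadrics. Hence $W$ is smooth over an open subset of the
line, with geometrically integral fibres of dimension $e(n-1)$. This gives the
first assertion and the bound on the dimension.

By \ref{general}(a), applied to each factor of $B$, we may divide $\ell$ by
$\ell(r)$. After a translation of $T$ the equation reads
$\varphi(u)=1+\gamma T$ with $\gamma\in B$. Adjoin $n$ scalar variables
$v=(v_1,\ldots,v_n)$. Over $F(v)$ one has $\varphi(v)\varphi\cong\varphi$. So,
putting $S=\varphi(v)T$, we see that $F(W)(v)$ is the function field of
$$
W':\qquad\varphi(u)=\varphi(v)+\gamma S,\qquad
\varphi(v)+\gamma S\mbox{ a unit}.
$$
This variety is geometrically integral for the same reason as $W$.

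Write $u=v+u_1$, and let $\beta$ be the polar form of $\varphi$. The equation
becomes
$$
\beta(v,u_1)=\gamma S-\varphi(u_1),
$$
which is linear in $v$. Let $W''$ be the open part of the scheme defined by
this equation on which $\beta(\,\cdot\,,u_1):F^n\to B$ is surjective. It is an
affine space bundle over an open subset of the space of pairs $(u_1,S)$, hence
it is rational.

It remains to see that $W'$ meets $W''$. Over $\overline F$ choose $v$ with
$\varphi(v)=1$, and a totally isotropic subspace orthogonal to $v$ with basis
$v^{(1)},\ldots,v^{(e)}$. This is possible since $n\geq2e+2$. If
$\omega_1,\ldots,\omega_e$ is a basis of $B$, then $S=0$ and
$u_1=\sum\omega_jv^{(j)}$ give a common point.
\qed

\subsection{Moves.}\label{moves}
Let $F_0$ be an extension of $\kappa$ not containing $\Lambda$. A {\em move}
over $F_0$ goes from a point $b\in F_0^m$ to the point $b'$ obtained by adding
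some $\delta\in F_0$ to one coordinate $b_i$. We require that the whole line
through $b$ in the $i$-th direction lies in $Z$.

For $\alpha\in A(F_0)$ one gets from $b(\alpha)$ to $b(\gamma_j\alpha)$ in
$3l+2$ moves, changing one coordinate at a time in the sequence
$$
\begin{array}{c}
(\alpha,0,0),\quad(\alpha,\gamma_j\alpha,0),\quad(\alpha,\gamma_j\alpha,1),
\\[1mm]
(\gamma_j\alpha,\gamma_j\alpha,1),\quad(\gamma_j\alpha,\gamma_j\alpha,0),\quad
(\gamma_j\alpha,0,0).
\end{array}
$$
These moves, for $1\leq j\leq s$, and their reverses are called the
{\em standard moves} of $\alpha$.

Let $M'$ be a field containing $F_0$ and $\kappa_N(t)$, but not $\Lambda$.
Given a move, put $y=x_i$ and $F=M'(x_j:0\leq j\leq m,\;j\neq i)$. We view $f$
and $h_b$ as functions of $y$ over $F$. The first is a polynomial divided by a
power of the irreducible polynomial $q(y)$. The second is a polynomial of
degree $d$, and $h_{b'}(y+\delta)=h_b(y)$. The sum of the degrees of the two
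numerators is bounded by a number $e_0$ which depends only on $g$ and $d$.

We say that the move {\em lifts over $M'$, at level $N$,} if there is an
$r\in F(y)$ such that
\begin{equation}\label{lifts}
\begin{array}{rcll}
(y-\theta)(r-\theta)&\in&D_N(F(\theta,y))&
\mbox{for each zero $\theta\in\overline F$ of $f$},\\[1mm]
(y-\theta)(r-\theta-\delta)&\in&D_N(F(\theta,y))&
\mbox{for each zero $\theta\in\overline F$ of $h_b$}.
\end{array}
\end{equation}
These conditions are preserved when $F$ is enlarged and when $N$ is increased.

\subsection{Proposition.}\label{link}
{\sl Let $M$ be a field of constants of level $N$, with
$n=2^{N+1}\geq2e_0+2$, and put $R=(e_0+1)n$. Suppose that a move from $b$ to
$b'$ over $\kappa$ and its reverse both lift over $M$. Then there is an
isomorphism over $K$
$$
L_b(T_1,\ldots,T_R)\;\cong\;L_{b'}(T_1,\ldots,T_R).
$$}

\ts
We enlarge $F$ to $K(x_j:j\neq0,i)$, and write $y'$ for the $i$-th coordinate
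on $V_{b'}$. List the monic irreducible factors $P_j\in F[y]$ of the numerator
of $f$, and then those of $h_b$. Put $\delta_j=0$ for the former and
$\delta_j=\delta$ for the latter. Let $\theta_j$ be a root of $P_j$ and put
$$
B=\prod_jF(\theta_j),\qquad\theta=(\theta_j)_j,\qquad
\theta'=(\theta_j+\delta_j)_j .
$$
The correspondence is given by
\begin{equation}\label{corresp}
\varphi_N(u'')=(y-\theta)(y'-\theta'),\qquad u''\in B^n.
\end{equation}
Let $\Omega$ be the function field of this variety over $F(y,y')$, with $n$
further variables adjoined.

The right hand side of (\ref{corresp}) is linear in $y'$. By (\ref{lifts}), at
$y'=r$ it is a unit and a value of $\varphi_N$. So Lemma~\ref{rat} shows that
$\Omega$ is purely transcendental over $F(y)$, of transcendence degree at most
$R$. The reverse move gives the same conclusion over $F(y')$, with the same
transcendence degree.

In particular each $P_j$ remains irreducible over $\Omega$. Take the norm from
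$\Omega(\theta_j)$ to $\Omega$ in (\ref{corresp}). By \ref{general}(b) we get
$$
P_j(y)\,P_j(y'-\delta_j)\;\in\;D_N(\Omega).
$$
The group $D_N(\Omega)$ also contains $q(y)$, $q(y')$ and all nonzero squares.
Therefore it contains $f(y)/f(y')$ and $h_b(y)/h_{b'}(y')$. By
\ref{general}(a), the two quadrics which define $V_b$ over $F(y)$ and the two
which define $V_{b'}$ over $F(y')$ become pairwise isomorphic over $\Omega$.

The function field over $\Omega$ of the product of these two quadrics is thus
purely transcendental over $L_b$ as well as over $L_{b'}$. Adjoining variables
until the transcendence degree is $R$ gives the result.
\qed

\section{Lifting the moves}\label{lift}

\subsection{Lemma.}\label{units}
{\sl Let $F$ be a field containing $\kappa(t)$. Let $\xi\in F$ be integral for
every admissible valuation of $F$, and assume $1+t\xi\neq0$. Then there is a
field of constants $M$, of some level $N$, such that $1+t\xi\in D_N(F')$ for
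every compositum $F'$ of $F$ and $M$ over $\kappa(t)$.}

\ts
If $F$ contains $\Lambda$, then $\varphi_N$ is isotropic over $F'$ and there is
nothing to prove. Otherwise, let $\mathcal H\subset F$ be the
$\kappa[t]$-algebra generated by the elements $1/q(y)$ and $y/q(y)$ for all
$y\in F$.

We claim that $t$ and $1/q(\xi)$ generate the unit ideal of $\mathcal H$. If
not, there is a valuation $w$ of $F$ which is nonnegative on $\mathcal H$ and
positive on these two elements. Since every $1/q(y)$ is $w$-integral, the
polynomial $q$ has no root in the residue field. So $w$ is admissible. But
$w(q(\xi))<0$ implies $w(\xi)<0$, contrary to the hypothesis.

It follows that $1+t\mathcal H$ contains a nonzero element $\epsilon$ of the
ideal $\mathcal H/q(\xi)$. (If $0\in1+t\mathcal H$, then $t$ is a unit and one
takes $\epsilon=1/q(\xi)$.) Now $\epsilon\xi\in\mathcal H$, so $\epsilon$ and
$\epsilon(1+t\xi)$ both lie in $1+t\mathcal H$. As $D_N(F')$ is a group, we may
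assume from now on that $\xi\in\mathcal H$.

There are then elements $y_0,\ldots,y_N$ of $F$, not necessarily distinct, such
that
$$
\xi=\frac{Q(y_0,\ldots,y_N)}{q(y_0)\cdots q(y_N)},
$$
where $Q$ is a polynomial over $\kappa[t]$ of degree at most two in each
variable. Identify $\Lambda$ with $\kappa^2$ so that its norm form is $q$. Put
$\eta_i=(y_i,1)\in\Lambda\otimes F$ and
$\eta=\eta_0\otimes\cdots\otimes\eta_N$. The coordinates of $\eta$ are the
squarefree monomials in the $y_i$. Hence
$Q(y_0,\ldots,y_N)=\widetilde Q(\eta)$ for a quadratic form $\widetilde Q$ on
$\Lambda^{\otimes(N+1)}$ with coefficients in $\kappa[t]$.

Since $\Lambda/\kappa$ is Galois, the map
$$
\Lambda^{\otimes(N+1)}\longrightarrow\bigoplus_{I\subset\{1,\ldots,N\}}\Lambda,
\qquad
\zeta_0\otimes\cdots\otimes\zeta_N\longmapsto
\Bigl(\;\prod_{i\notin I}\zeta_i\prod_{i\in I}\overline{\zeta_i}\;\Bigr)_I
$$
is an isomorphism of vector spaces. Here the first product includes $i=0$. We
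use this map to regard $\varphi_N$ as a form on
$\Lambda^{\otimes(N+1)}\otimes\kappa_N$. All components of the image of a pure
tensor have the same norm, so
$$
\varphi_N(\eta)=\lambda\,q(y_0)\cdots q(y_N),\qquad\mbox{where }
\lambda=\prod_{i=1}^N(1+\lambda_i)\neq0 .
$$
Therefore
$$
1+t\xi=\frac{(\varphi_N+t\lambda\widetilde Q)(\eta)}{\varphi_N(\eta)} .
$$
By \ref{general}(c), the forms $\varphi_N+t\lambda\widetilde Q$ and $\varphi_N$
are isometric over $O_N$. Let $M$ contain the coefficients of an isometry. Then
both numerator and denominator lie in $D_N(F')$.
\qed

\subsection{Lemma.}\label{generic}
{\sl Let $Y\subset A$ be a geometrically integral closed subvariety. There is a
field of constants $M$ such that the standard moves of the generic point of $Y$
lift over $M(Y)$, at the level of $M$.}

\ts
It suffices to treat one move. Put $F=\kappa(Y)(t)(x_j:j\neq i)$ and $y=x_i$.
We look for a function $r$ which is close to $y$ near the boundary of the tube
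and close to $y+\delta$ near the boundary of the ball. Define
$$
\widetilde h=\frac{h_b}{q(y)^{d/2}},\qquad
H=\frac{\Theta\bigl((x_j-b_j)_{j\neq i}\bigr)}{t^{2d}},\qquad
S=\frac f{\widetilde hH^2},\qquad
r=y+\delta\,\frac S{1+S}.
$$

At $y=\infty$ the function $\widetilde h$ takes a value in $\kappa^\times$. The
value of $f$ there is a function of the other $x_j$, and it equals $t^d$ at
$x_j=b_j$ because the line of the move lies in $Z$. Since $H$ vanishes at
$x_j=b_j$, it follows that $S(\infty)$ is finite and different from $-1$. So
$r$ is well defined and has a pole at $y=\infty$. In particular the expressions
in (\ref{lifts}) are nonzero.

Modulo squares, these expressions are
$$
1+\frac\delta{y-\theta}\cdot\frac S{1+S}\qquad\mbox{and}\qquad
1-\frac\delta{y-\theta}\cdot\frac1{1+S}
$$
respectively. Let $w$ be an admissible valuation of $F(\theta,y)$ and put
$\tau=w(t)$. By Lemma~\ref{units} it suffices to show that the relevant
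expression is congruent to $1$ modulo $t$ in the ring of $w$.

By (\ref{bdd}), $\delta$ and all $b_j$ are $w$-integral. Put
$\mu=\min_{j\neq i}w(x_j-b_j)$, where $j=0$ is included. The functions
$g_1,\ldots,g_d$ vanish on the line given by $x_j=b_j$ for $j\neq i$. So
(\ref{lip}) and (\ref{theta}) give
\begin{equation}\label{near}
w(\Theta(g))\geq d\mu,
\end{equation}
and this remains true when $\theta$ is substituted for $y$. Furthermore
$w(H)=d(\mu-2\tau)$.

Suppose first that $f(\theta)=0$. Then $w(\Theta(g))=d\tau$ at $y=\theta$, so
$\mu\leq\tau$ and $w(H)\leq-d\tau$. It follows that
$$
w(\widetilde h)=d\min(\mu,w(y-b_i))-d\min(0,w(y))\;\leq\;d\tau .
$$
Hence $w(S)\geq w(f)+d\tau$. By (\ref{lip}) we have
$w(f)\geq\max(0,w(y-\theta))$. Thus $w(S)>0$ and
$$
w\bigl(S/(1+S)\bigr)=w(S)\geq w(y-\theta)+d\tau,
$$
as required.

Suppose next that $h_b(\theta)=0$. Then $\min(\mu,w(\theta-b_i))=3\tau$, so
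$\mu\geq3\tau$ and $w(H)\geq d\tau$. By (\ref{near}) we have $w(f)=d\tau$.
Hence $w(1/S)\geq w(\widetilde h)+d\tau$. The polynomial $h_b(y)$ now has
$w$-integral coefficients, so $\widetilde h$ is a polynomial in $1/q(y)$ and
$y/q(y)$ with $w$-integral coefficients. Therefore (\ref{lip}) gives
$w(\widetilde h)\geq\max(0,w(y-\theta))$. Thus $w(S)<0$ and
$$
w\bigl(1/(1+S)\bigr)=w(1/S)\geq w(y-\theta)+d\tau .
$$
This finishes the proof.
\qed

\subsection{Proposition.}\label{uniform}
{\sl There is a single field of constants $M$ over which the standard moves of
all points $\alpha\in A(\kappa)$ lift.}

\ts
We prove the statement for the points of an arbitrary subset
$\Sigma\subset A(\kappa)$, by noetherian induction on its closure $Y$. We may
assume that $Y$ is irreducible. Having a dense set of rational points, it is
then geometrically integral. Choose $M$, of level $N$, as in
Lemma~\ref{generic}.

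Consider a standard move of the generic point of $Y$. Factor $f$ and $h_b$ over
$M(Y)(x_j:j\neq i)$, and let $P_j$ and $\delta_j$ be as in the proof of
Proposition~\ref{link}. Condition (\ref{lifts}) says that
$P_j(r-\delta_j)\neq0$ and that there are congruences
$$
\varphi_N(u_j(T))\equiv(y-T)(r-T-\delta_j)\pmod{P_j(T)},
$$
where the $u_j$ are vectors of polynomials in $T$ over
$M(Y)(x_0,\ldots,x_m)$.

The factorizations and congruences involve only finitely many rational
functions. So there is a dense open subset $Y'$ of $Y_M$ at whose $M$-points
they can all be specialized, the nonzero functions remaining nonzero. A
specialized congruence still holds modulo every irreducible factor of the
specialized $P_j$. Hence the standard moves of all points of $\Sigma\cap Y'$
lift over $M$.

A dense set of rational points of $Y$ remains dense in $Y_M$. So the other
points of $\Sigma$ are not dense in $Y$, and the induction hypothesis provides
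a field of constants for them. Any field of constants which contains this one
and $M$ serves for all of $\Sigma$.
\qed

\section{Rational points of $V_b$}\label{points}

\subsection{Proposition.}\label{obstr}
{\sl Let $k'$ be a field containing $k$, and let $K'$ and $L'_b$ be the
fraction fields of $K\otimes_kk'$ and $L_b\otimes_kk'$. Suppose that $L'_b$ has
a valuation which is trivial on $K'$ and has residue field $K'$. Then $b$ and
$b(\alpha_1)$ are joined by a chain of rational curves in $Z$.}

\ts
Put $\kappa'=k'(E^{N+3})$, so that $K'\subset\Frac\,\kappa'[[t,z]]$. For a real
number $\rho>0$, let $w_\rho$ be the monomial valuation of this fraction field
with $w_\rho(t)=1$ and $w_\rho(z)=\rho$. Its residue field is $\kappa'$ or a
rational function field over $\kappa'$.

The given valuation specializes $(x_1,\ldots,x_m)$ to a point
$\overline x\in(\PP^1)^m(K')$. Let $x(\rho)$ be the reduction of $\overline x$
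at $w_\rho$. It is also the reduction of $(x_1,\ldots,x_m)$ at the composite
$w$ of the given valuation with $w_\rho$. By (\ref{aniso}), the form
$\varphi_N\perp-\nu q$ is anisotropic over the residue field of $w$. In
particular $w$ is admissible.

The first equation of $V_b$ reads
$$
\varphi_N(u)-\nu\,\Theta(g)=t^d,
$$
and $\Theta(g)$ is a value of $q$. By \ref{general}(d) we get
$w(\Theta(g))\geq w(t^d)>0$, so $w(g_j)>0$ for all $j$. The reduction of
$(x_0,\ldots,x_m)$ lies in $U$, and hence in $\widehat Z$. Thus $x(\rho)\in Z$
for every $\rho$. For $\rho<1$ the coordinate $x_0=z/t$ reduces to $\infty$,
which forces $x(\rho)=b(\alpha_1)$.

For $\rho>4$ we have $c=\epsilon t^{3d}$, where $\epsilon$ reduces to $1$. The
second equation of $V_b$ reads
$$
\epsilon^{-1}\varphi_N(u'/t^{3d/2})-\nu\,\Theta(x_0,x_1-b_1,\ldots,x_m-b_m)
=t^{3d}.
$$
The same argument now gives $w(x_j-b_j)>0$ for all $j$. So $x(\rho)=b$.

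It remains to see how $x(\rho)$ varies with $\rho$. Use the Segre embedding and
clear denominators to write $\overline x$ as a series $\sum\xi_{ij}t^iz^j$,
whose coefficients $\xi_{ij}$ are vectors over $\kappa'$. Its Newton polygon
has finitely many vertices. If the minimum of $i+\rho j$ on the polygon is
attained at a single vertex $(i,j)$, then $x(\rho)$ is the point $[\xi_{ij}]$.
Otherwise the minimum is attained along an edge. Then the closure of $x(\rho)$
is the image of the map
$$
\PP^1\longrightarrow(\PP^1)^m,\qquad
\zeta\longmapsto\Bigl[\;\sum_{(i,j)\ {\rm on\ the\ edge}}\xi_{ij}\zeta^j\;\Bigr].
$$
This image lies in $Z$. It contains the points which belong to the two ends of
the edge, at $\zeta=0$ and $\zeta=\infty$. Running through the edges gives the
required chain.
\qed

\subsection{Conclusion.}\label{concl}
Fix $M$ as in Proposition~\ref{uniform}, of a level $N$ with
$2^{N+1}\geq2e_0+2$. This fixes the field $K$ and the number $R$ of
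Proposition~\ref{link}. Let $X_\sigma$ be an affine model over $k$ of the field
$$
L_{b(\alpha_\sigma)}(T_1,\ldots,T_R).
$$
This field is regular over $k$. In its defining equations only the point
$b(\alpha_\sigma)$ depends on $\sigma$, and that point is computed with the
group law of $E$. All other data are finite in number and have been chosen once
and for all. Hence equations for $X_\sigma$ can be computed from $\sigma$.

If $\sigma\in\Gamma$, a finite sequence of standard moves of points of
$A(\kappa)$ leads from $b(\alpha_1)$ to $b(\alpha_\sigma)$. By
Propositions~\ref{uniform} and~\ref{link}, each move gives an isomorphism of
fields, always with the same $R$. Their composition shows that $X_\sigma$ and
$X_1$ are birational.

Conversely, suppose that $X_\sigma$ and $X_1$ are stably birational over a
field $k'$. Then there are finitely generated, purely transcendental extensions
$\mathcal L_\sigma$ of $L'_{b(\alpha_\sigma)}$ and $\mathcal L_1$ of
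$L'_{b(\alpha_1)}$ which are isomorphic over $k'$. Let $\mathcal L$ be either
of them. It is the function field of a geometrically rational variety over
$K'$. So $K'$ is algebraically closed in $\mathcal L$, and
$E(\mathcal L)=E(K')$. On the other hand $K'$ is algebraic over $k'(E^{N+5})$,
which is generated over $k'$ by coordinates of points of $E$.

Therefore $K'$ is the algebraic closure in $\mathcal L$ of the field generated
by $k'$ and the coordinates of the points of $E(\mathcal L)$. It follows that
our isomorphism maps $K'$ onto itself.

The smooth point of \ref{eqs} gives a valuation of $\mathcal L_1$ which is
trivial on $K'$ and has residue field $K'$. Transport it to $\mathcal L_\sigma$
and restrict it to $L'_{b(\alpha_\sigma)}$. Proposition~\ref{obstr} and
Lemma~\ref{chain} then show that $\sigma\in\Gamma$. This proves
Theorem~\ref{main}.

\section{Perfect closures}

\subsection{}
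We now prove Proposition~\ref{perf}. One implication is contained in
Theorem~\ref{main}. For the other, assume that $p$ is odd and that the two
perfect closures are isomorphic. Write $K^{\rm pf}$ for the perfect closure of
$K$. Applying powers of Frobenius, one sees that every point of $E$ over either
field is defined over $K^{\rm pf}$. So, as in \ref{concl}, the isomorphism
preserves $K^{\rm pf}$. We obtain a valuation of $L_{b(\alpha_\sigma)}$ which
is trivial on $K$ and has residue field contained in $K^{\rm pf}$.

The proof of Proposition~\ref{obstr} applies to this valuation with two
changes. First, $w_\rho$ is replaced by its unique extension to the perfect
closure. The residue field undergoes a purely inseparable extension, and
$\varphi_N\perp-\nu q$ stays anisotropic by Springer's theorem on extensions of
odd degree \cite[\S18]{EKM}. Second, $\overline x$ is now a series in
$t^{1/p^j}$ and $z^{1/p^j}$ with coefficients in $\kappa_N^{1/p^j}$, for some
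$j$. Its Newton polygon gives a chain of rational curves as before, and
$\sigma\in\Gamma$ by Lemma~\ref{chain}.

\subsection{Galois groups.}
By a theorem of Pop \cite{Pop}, two infinite finitely generated fields with
isomorphic absolute Galois groups have isomorphic perfect closures. So for odd
$p$, no algorithm decides whether two finitely generated fields of
characteristic $p$ have isomorphic absolute Galois groups.

\subsection{Remark.}
The dimension of the $X_\sigma$ is large, and we have not estimated it. These
varieties dominate a power of $E$, so the construction does not show that
rationality is undecidable over $\FF_p$.

\end{document}
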